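\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\dE}{\mathbb E}
\newcommand{\dP}{\mathbb P}
\newcommand{\dR}{\mathbb R}
\newcommand{\dC}{\mathbb C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\PGW}{\mathrm{PGW}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\mmse}{\mathrm{mmse}}
\newcommand{\eps}{\varepsilon}
\newcommand{\IND}{\mathbf 1}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Delocalization and Gaussian entries for the eigenvectors\\ of sparse Erd\H{o}s-R\'enyi graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

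\begin{document}
\maketitle

\begin{abstract}
We study the adjacency matrix of the Erd\H{o}s-R\'enyi graph with $n$ vertices and fixed average degree $d$. Near almost every energy where the limiting Galton-Watson tree has absolutely continuous spectrum, we prove that all but a vanishing proportion of the eigenvectors are spread over a macroscopic set of vertices. Their entries are asymptotically Gaussian, with a variance given by the resolvent of the tree. In particular, for $d$ large enough, a positive fraction of any orthonormal eigenbasis is delocalized. The proof views a vector as a real mark on the graph and bounds its microstates entropy. The same bound yields a local law on every scale $\eta\gg 1/n$.
\end{abstract}

\section{Introduction}

\subsection{Eigenvectors of sparse random graphs}

\paragraph{Background}
Let $G_n$ be the Erd\H{o}s-R\'enyi graph on $\{1,\dots,n\}$ with edge probability $d/n$. We denote by $\lambda_1,\dots,\lambda_n$ the eigenvalues of its adjacency matrix and by $u_1,\dots,u_n$ an arbitrary real orthonormal basis of eigenvectors. An eigenvector is delocalized if no small fraction of the vertices carries a sizeable part of its $\ell^2$ mass. By analogy with Berry's random wave conjecture, the entries $\sqrt n\,u_k(v)$ are then expected to be asymptotically Gaussian.

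We review what is known, by decreasing degree. For $d\geq n^{\eps}$, bulk eigenvectors have Gaussian entries \cite{BHY}. Delocalization holds for $d\ge(\ln n)^C$ \cite{EKYY}, and in the bulk away from the origin for $d\gg\sqrt{\ln n}$ \cite{ADK}. At fixed degree, the strongest results concern random \emph{regular} graphs. Their eigenvectors are delocalized \cite{HY}, and bulk universality of their eigenvalues is the subject of the recent preprint \cite{OAI}. Backhausz and Szegedy \cite{BS} proved that their almost eigenvectors are asymptotically Gaussian with some variance in $[0,1]$. The value $0$ is allowed, so this does not by itself give delocalization. The variance is $1$ at the spectral edge \cite{HHY}, and the theorem of \cite{BS} was extended to trees of finite cone type in \cite{DM}.

For $G_n$ with $d$ fixed, the limiting tree is random and far less is known. The limiting eigenvalue distribution has a dense set of atoms \cite{Salez}, whose eigenspaces contain many localized vectors. It has a continuous part if and only if $d>1$ \cite{BSV}. Arras and Bordenave \cite{AB} proved that the tree has absolutely continuous spectrum when $d$ is large. The general tool for passing from the tree to finite graphs is quantum ergodicity \cite{AS}. It tests most eigenvectors against a given observable, and it leaves open that each of them lives on its own set of $o(n)$ vertices. For the related Anderson model on random regular graphs, the existence of such a non-ergodic extended phase has been debated at length in physics \cite{DAKS,TMS}. To our knowledge, there was no fixed $d$ for which every eigenbasis of $G_n$ was known to contain a positive fraction of delocalized vectors.

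\paragraph{The limiting tree}
From now on $d$ is fixed. Let $T$ be the Galton-Watson tree with root $o$ and Poisson$(d)$ offspring, and call its law $\PGW$. Its adjacency operator $A$ is a.s.\ essentially self-adjoint \cite{BLS}. Let $\mu_T$ be the spectral measure of $A$ at the root and let $g(z)=\int (x-z)^{-1}d\mu_T(x)$. The empirical distribution of the $\lambda_k$ converges in probability to $\mu=\dE\mu_T$ \cite{BL}. For almost every $E\in\dR$, the limit $g(E)=g(E+i0)$ exists a.s., and
$$
\rho(E)=\frac1\pi\,\dE\Im g(E)
$$
is the density of $\dE\mu_T^{\rm ac}$, the mean of the absolutely continuous part of $\mu_T$. For $\rho(E)>0$, let $\cW_E$ be the law of
$$
\Big(T,\ \sqrt{\frac{\Im g(E)}{\pi\rho(E)}}\ \mathcal N\Big),
$$
where $\mathcal N$ is an independent standard Gaussian variable. The second coordinate has variance $1$.

\paragraph{Gaussian entries}
Write $[G,v]$ for the connected component of $v$ in $G$, rooted at $v$. For $x\in\dR^n$ we set
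$$
\bar U(G,x)=\frac1n\sum_{v=1}^n\delta_{([G,v],\,x_v)}.
$$
Rooted graphs carry the local topology, and $\dist$ denotes any metric for weak convergence.

\begin{theorem}\label{thA}
For Lebesgue-almost every $E$ such that $\rho(E)>0$, we have $\mu([E-\delta,E+\delta])\sim2\delta\rho(E)$ as $\delta\to0$, and for every $\eps>0$,
$$
\lim_{\delta\to0}\limsup_{n\to\infty}\frac1{\delta n}\,\dE\,\#\Big\{k:\ |\lambda_k-E|\le\delta,\ \dist\big(\bar U(G_n,\sqrt n\,u_k),\cW_E\big)\ge\eps\Big\}=0 .
$$
\end{theorem}

The statement is about the entries of each individual eigenvector. Since the limit has variance $1$, no mass is lost on a set of $o(n)$ vertices. More precisely, call a unit vector $u$ \emph{$(\eps,c)$-delocalized} if $\sum_{v\in B}u(v)^2\le\eps$ for every set $B$ of at most $cn$ vertices.

\begin{corollary}\label{corB}
For every $\eps>0$ there is $c>0$ such that, with probability tending to $1$, at least $(\int\rho-\eps)n$ of the vectors $u_1,\dots,u_n$ are $(\eps,c)$-delocalized.
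\end{corollary}

By \cite{AB}, $\int\rho>0$ for all $d$ larger than some $d_0$, so a positive fraction of the eigenvectors is delocalized for these $d$. No assumption on the size of $d$ or on the moments of $g(E)$ enters the proofs. On the other hand, we do not determine for which $d$ and $E$ the density $\rho(E)$ is positive, and we say nothing about the singular part of the spectrum.

\paragraph{A local law at the optimal scale}
Let $R(z)=(A-z)^{-1}$ denote the resolvent of the graph under consideration. For $G_n$, set
$$
\nu_n(z)=\frac1n\sum_{v=1}^n\delta_{([G_n,v],\,R_{vv}(z))},
$$
and let $\nu_E$ be the law of $(T,g(E))$.

\begin{theorem}\label{thC}
Let $\eta_n\to0$ with $n\eta_n\to\infty$. For every bounded Borel set $B\subset\{\rho>0\}$ and every $\eps>0$,
$$
\lim_{n\to\infty}\int_B\dP\big(\dist(\nu_n(E+i\eta_n),\nu_E)>\eps\big)\,dE=0 .
$$
\end{theorem}

The condition $n\eta_n\to\infty$ only asks that $\eta_n$ be large compared to the eigenvalue spacing.

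\subsection{The microstates entropy of a vector}

Our starting point is the work of Bordenave, Guionnet and Male \cite{BGM}, which extends the entropy of Bordenave and Caputo \cite{BC} to real marks. They quantize the marks and count graphs with a prescribed neighborhood distribution. The resulting rate function is a vertex entropy minus $d/2$ times an edge entropy, and large deviations of the eigenvalues follow by contraction.

We take as mark a vector which depends on the graph, perturbed by a Gaussian field. The large deviation upper bound then becomes an inequality that every vector on a typical graph must satisfy. For an almost eigenvector, the reverse inequality holds as well, and the case of equality forces Gaussian entries. We apply this twice. For a Gaussian vector with covariance $\Im R(z)$, it shows that $\Im R_{vv}(z)$ is a constant multiple of its value on the tree. Adding a leaf to the graph shows that the constant is $0$ or $1$, and by continuity in $\Im z$ it is $1$. This is Theorem \ref{thC}. It prevents loss of mass in the second application, to the eigenvectors themselves.

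Several ingredients come from earlier work. Typical processes, and the idea of combining a star-edge entropy inequality with Gaussian smoothing, are due to Backhausz and Szegedy \cite{BS}. The Green function is used in this context in \cite{DM}, and the variables $f_{uv}$ below are the non-backtracking eigenfunctions of \cite{AS}. Lowering $\Im z$ by continuity is classical for local laws, see \cite{EKYY}.

\subsection{Organization of the paper}

Section \ref{sec:entropy} states the entropy inequality and its consequence for solutions of the eigenvalue equation. Both are proved in Section \ref{sec:proofs}. Theorem \ref{thC} is proved in Section \ref{sec:local}, and Theorem \ref{thA} and Corollary \ref{corB} in Section \ref{sec:eigen}. Section \ref{sec:dos} shows that $\rho$ is the density of $\mu$ on $\{\rho>0\}$.

\section{Microstates entropy for vectors on sparse graphs}\label{sec:entropy}

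\subsection{Marked graphs}

\paragraph{Neighborhood distribution}
For a graph $G$ on $n$ vertices, $U(G)$ is the law of $[G,v]$ with $v$ uniform. If $x$ is a vector indexed by the vertices, $U(G,x)$ is the law of the same rooted graph with each vertex $w$ marked by $x_w$. Thus $\bar U(G,x)$ retains only the mark of the root. We have $U(G_n)\to\PGW$ in probability, and there is a constant $C_0$ such that, with probability tending to $1$,
\begin{equation}\label{eq:deg}
\sum_v\deg(v)^4\le C_0n .
\end{equation}
Along graphs with $U(G)\to\PGW$ and vectors with $\|x\|^2=O(n)$, the laws $U(G,x)$ are tight and their limits are unimodular. We refer to \cite{AL} for unimodularity.

\paragraph{Conditioning on the tree}
Let $(T,X)$ be a unimodular marked tree with $T\sim\PGW$. We put the offspring of each vertex in uniform random order. We write $\dE_T$, $H_T$, $h_T$ and $I_T$ for expectation, entropy, differential entropy and mutual information under the conditional law of the marks given $T$. By unimodularity, this conditional law a.s.\ does not depend on the position of the root, and whatever holds a.s.\ at the root holds a.s.\ at every vertex. The \emph{star} $S$ consists of $o$ and its neighbors. We write $X_S$ for the restriction of $X$ to $S$, and $X_{ov}=(X_o,X_v)$.

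For adjacent $u,v$, the \emph{branch} $T_{uv}$ is the component of $u$ after deletion of the edge $uv$. We use three standard facts.
\begin{enumerate}
\item[(P1)] Under the edge-rooted law $d^{-1}\dE\sum_{v\sim o}$, the branches $T_{vo}$ and $T_{ov}$ are independent with law $\PGW$.
\item[(P2)] If $T^+$ is $T$ with one more leaf attached to the root, the law of $T^+$ is absolutely continuous with respect to $\PGW$.
\item[(P3)] A measurable function of $T$ which does not depend on the root is a.s.\ constant on $\{T\text{ infinite}\}$ \cite[Section 4]{AL}.
\end{enumerate}

\subsection{The resolvent of the tree}

\paragraph{Recursions}
Let $z=E+i\eta$ with $\eta>0$, and let $g_{uv}$ be the diagonal entry at $u$ of the resolvent of $T_{uv}$. Schur's formula gives, for $v\sim o$,
\begin{equation}\label{eq:schur}
-\frac1{R_{oo}}=z+\sum_{w\sim o}g_{wo},\qquad -\frac1{g_{ov}}=z+\sum_{w\sim o,\,w\ne v}g_{wo},\qquad R_{oo}=\frac{g_{ov}}{1-g_{ov}g_{vo}},\qquad R_{vo}=-g_{vo}R_{oo},
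\end{equation}
and $R_{oo}=g$. We also use the identity $\Im R=\eta RR^*$. For fixed $z$, the entries of $R(z)$ near the root pass to the limit along graphs with $U(G)\to\PGW$ \cite{BL,BLS}.

\paragraph{Regular energies}
If $F$ is the Cauchy transform of a probability measure, the classical weak type estimate \cite[Chapters I--III]{Stein} reads
\begin{equation}\label{eq:weak}
\mathrm{Leb}\Big\{E:\ \sup_{\eta>0}|F(E+i\eta)|>t\Big\}\le C/t .
\end{equation}
Let $\Sigma$ be the set of $E$ which are not an eigenvalue of any finite tree, for which $g(E)$ exists and is finite a.s., and such that
$$
0<\rho(E)<\infty,\qquad \dE\sup_{\eta>0}|g(E+i\eta)|^{1/2}<\infty .
$$
By \eqref{eq:weak}, $\Sigma$ differs from $\{\rho>0\}$ by a null set. Note that $0\notin\Sigma$.

Let $E\in\Sigma$. Almost surely, all $g_{uv}(E)$ and $R_{uv}(E)$ exist, are finite and non-zero, and satisfy \eqref{eq:schur}. Since $\Im g=|g|^2\sum_{v\sim o}\Im g_{vo}$, the probability $q$ that $\Im g(E)=0$ solves $q=e^{d(q-1)}$. As $q<1$, it is the extinction probability. Finite trees have a real resolvent at $E$, so a.s.
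\begin{equation}\label{eq:01}
\Im g_{uv}(E)>0\quad\text{if and only if $T_{uv}$ is infinite.}
\end{equation}

\subsection{Entropy of typical marks}

\begin{definition}
A law $\cL$ of a rooted graph with real marks is \emph{typical} if, for every neighborhood $\mathcal O$ of $\cL$,
$$
\limsup_{n\to\infty}\dP\big(\exists x\in\dR^n:\ U(G_n,x)\in\mathcal O\big)>0 .
$$
\end{definition}

A typical law is unimodular and its graph has law $\PGW$. The non-typical laws are covered by countably many open sets for which the above probability tends to $0$. By a diagonal argument, we may therefore fix sets $\cG_n$ of graphs, with $\dP(G_n\in\cG_n)\to1$, which have the following property. Along any sequence of graphs $G\in\cG_n$, \eqref{eq:deg} holds, $U(G)\to\PGW$, and every limit point of $U(G,x)$ is typical, whatever the vectors $x$.

\begin{theorem}[Entropy inequality]\label{th:entropy}
Let $(T,X)$ be typical with $\dE X_o^2<\infty$. Fix $s>0$ and $z$ with $\Im z>0$. Given $T$, let $Z$ be a circular complex Gaussian field with covariance $\Im R(z)$, independent of $X$, and let $Y=\sqrt sX+Z$. Then
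$$
\frac12\,\dE\sum_{v\sim o}I_T(X_{ov};Y_{ov})\le\dE\, I_T(X_S;Y_S)<\infty .
$$
\end{theorem}

\begin{theorem}[Typical eigenfunctions]\label{th:gauss}
Let $E\in\Sigma$ and let $(T,X)$ be typical, with $\dE X_o^2<\infty$ and $AX=EX$. There is a constant $\theta\ge0$ such that, given $T$, the variable $X_o$ is Gaussian with variance $\theta\Im g(E)$.
\end{theorem}

The conditional mean is not specified here. It will vanish in both applications.

\section{Proofs of Theorem \ref{th:entropy} and Theorem \ref{th:gauss}}\label{sec:proofs}

\subsection{Discrete marks}

We first count marked graphs as in \cite{BC,BGM}. We need marks on vertices and entropies conditioned on the whole tree, so we give a direct proof.

\begin{proposition}\label{prop:count}
Let $\mathcal E_n$ be sets of graphs satisfying \eqref{eq:deg}, with $\ln\dP(G_n\in\mathcal E_n)=o(n)$, and let $G$ be $G_n$ conditioned on $\mathcal E_n$. Let $c\in(\mathbb Z^2)^n$ be random with $\dE\|c\|^2=O(n)$. Assume that $U(G,c)$ converges in probability to the law of a marked tree $(T,c)$, with $T\sim\PGW$. Then
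$$
\limsup_{n\to\infty}\frac1nH(c\,|\,G)\le\dE\Big[H_T(c_S)-\frac12\sum_{v\sim o}H_T(c_{ov})\Big].
$$
\end{proposition}

\begin{proof}
Fix an integer $r$. For a directed edge $(u,v)$, set $t^0_{uv}=*$. Let $t^{j+1}_{uv}$ be the multiset $\{t^j_{wu}:w\sim u,\,w\ne v\}$ if it has at most $r$ elements, and $*$ otherwise. The type $t_{uv}=t^r_{uv}$ takes finitely many values. By induction $t^j$ is a function of $t^{j+1}$, so $t_{uv}$ is a function of $(t_{wu})_{w\ne v}$. Set $\ell_{uv}=(t_{uv},c_u)$.

List the neighbors $u_1,\dots,u_k$ of each vertex $v$ in uniform random order, and let $\sigma_v=(c_v,\ell_{u_1v},\dots,\ell_{u_kv})$. This list determines the pair $(\ell_{u_iv},\ell_{vu_i})$ attached to each half-edge at $v$. Let $m_{\ell\ell'}$ be the total number of half-edges with pair $(\ell,\ell')$. Given the $\sigma_v$, the ordered graph is a matching of the half-edges in which $(\ell,\ell')$ is matched with $(\ell',\ell)$. There are at most $\prod_{\ell,\ell'}(m_{\ell\ell'}!)^{1/2}$ such matchings. Hence, with $o$ a uniform vertex,
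\begin{equation}\label{eq:code}
H(G)+n\,\dE\ln(\deg(o)!)+H(c\,|\,G)\le nH(\sigma_o)+\frac12\,\dE\sum_{\ell,\ell'}\ln (m_{\ell\ell'}!) .
\end{equation}

Let $m$ be the number of edges. From the explicit law of $G_n$,
$$
H(G)=\dE m\,\ln(n/d)+nd/2+o(n),\qquad \dE m=nd/2+o(n).
$$
Grouping the pairs $(\ell,\ell')$ into finitely many classes can only increase the last sum in \eqref{eq:code}. By Stirling's formula, the last term of \eqref{eq:code} is then at most
$$
\dE m\,\ln n+\frac{nd}2\big(\ln d-1-H(\text{class of }(\ell_{vo},\ell_{ov}))\big)+o(n),
$$
where the entropy is computed on $(T,c)$ under the edge-rooted law.

There is a fixed law $Q$ on lists such that $-\ln Q(\sigma_o)\le C\sum_{v\in S}\ln(2+|c_v|)$. By \eqref{eq:deg} and the Cauchy-Schwarz inequality, this sum is bounded in $L^2$. Relative entropy with respect to $Q$ is lower semi-continuous, so the $\limsup$ of $H(\sigma_o)$ is at most its value on $(T,c)$. Letting $n\to\infty$ and then refining the classes, we obtain, with all terms on the right computed on the tree,
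$$
\limsup_n\frac1nH(c\,|\,G)\le H(\sigma_o)-\dE\ln(\deg(o)!)+d\ln d-d-\frac d2H(\ell_{vo},\ell_{ov}).
$$
The types $(t_{vo})_{v\sim o}$ are independent copies of a variable $t$, and so are $t_{vo}$ and $t_{ov}$ by (P1). Thus
\begin{align*}
H(\sigma_o)&=H(\deg(o))+dH(t)+H\big(c_S\,|\,(t_{vo})_{v\sim o}\big),\\
H(\ell_{vo},\ell_{ov})&=2H(t)+H(c_{ov}\,|\,t_{vo},t_{ov}).
\end{align*}
For the Poisson law, $H(\deg(o))-\dE\ln(\deg(o)!)=d-d\ln d$. The bound therefore reduces to
$$
H\big(c_S\,|\,(t_{vo})_{v\sim o}\big)-\frac d2H(c_{ov}\,|\,t_{vo},t_{ov}).
$$
Conditioning on all of $T$ decreases the second entropy. As $r\to\infty$, the types determine the branches $T_{vo}$ up to isomorphism, so the first entropy decreases to $\dE H_T(c_S)$.
\end{proof}

\subsection{Proof of Theorem \ref{th:entropy}}

\paragraph{Independent coordinates.}
For a function $y$ on $T$ and $u\sim v$, set
$$
f_{uv}(y)=y_u+g_{uv}y_v,\qquad b_o(y)=((A-z)y)_o .
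$$
By \eqref{eq:schur}, $y_o=R_{oo}\big(b_o-\sum_{v\sim o}f_{vo}\big)$. The map $y_S\mapsto(b_o,(f_{vo})_{v\sim o})$ is thus a linear bijection, and its determinant has modulus $1/|R_{oo}|$. The map $y_{ov}\mapsto(f_{vo},f_{ov})$ has determinant of modulus $|1-g_{ov}g_{vo}|$.

Write $Z=\sqrt\eta\,R\xi$, with $(\xi_w)$ independent standard complex Gaussian variables, and let $R^{uv}$ be the resolvent of $T_{uv}$. Restricting the equation $(A-z)Re_w=e_w$ to $T_{uv}$ gives
\begin{equation}\label{eq:indep}
f_{uv}(Z)=\sqrt\eta\sum_{w\in T_{uv}}R^{uv}_{uw}\,\xi_w,\qquad b_o(Z)=\sqrt\eta\,\xi_o .
\end{equation}
So $f_{uv}(Z)$ has variance $\Im g_{uv}$, and in each of the two systems of coordinates the coordinates of $Z$ are independent. It follows that
\begin{align*}
h_T(Z_S)&=\ln(\pi e\eta)+\sum_{v\sim o}\ln(\pi e\Im g_{vo})+2\ln|R_{oo}|,\\
h_T(Z_{ov})&=\ln(\pi e\Im g_{vo})+\ln(\pi e\Im g_{ov})-2\ln|1-g_{ov}g_{vo}| .
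\end{align*}
All these terms are integrable, because $|g|\le1/\eta$, $|g|^{-1}\le|z|+\deg(o)/\eta$ and $\Im g\ge\eta|g|^2$.

\paragraph{The Gaussian field.}
We claim that
$$
\int\ln|x-z|\,d\mu(x)=-\dE\ln|R_{oo}|-\frac12\,\dE\sum_{v\sim o}\ln|1-g_{ov}g_{vo}| .
$$
Apply $2\partial_z$ to both sides. The left side gives $-\dE R_{oo}$. By \eqref{eq:schur} and unimodularity, the right side gives $-\dE R_{oo}(1+\sum_vg_{vo}')+\dE R_{oo}\sum_vg'_{vo}$, which is the same. The difference of the two sides is therefore constant, and it tends to $0$ as $z\to i\infty$. We deduce that
\begin{equation}\label{eq:bethe}
\dE\Big[h_T(Z_S)-\frac12\sum_{v\sim o}h_T(Z_{ov})\Big]=\ln(\pi e\eta)-2\int\ln|x-z|\,d\mu(x).
\end{equation}

\paragraph{Quantization.}
Since $(T,X)$ is typical, there are, along a subsequence, sets $\mathcal E_n$ of probability at least $1/n$ and vectors $x=x(G)$ such that \eqref{eq:deg} holds on $\mathcal E_n$ and $U(G,x)$ converges to the law of $(T,X)$ uniformly on $\mathcal E_n$. Truncating $x$ at a slowly growing level, we may assume $\|x\|^2=O(n)$.

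Let $G$ be $G_n$ conditioned on $\mathcal E_n$, and let $y=\sqrt s\,x+\sqrt\eta\,R(z)\xi$ on $G$. The covariance $\Im R(z)$ converges locally, and its norm is at most $1/\eta$. By the Gaussian Poincar\'e inequality, applied to Lipschitz functions of a ball of given shape, $U(G,y)$ converges in probability to the law of $(T,Y)$.

Let $[y]_\delta\in(\mathbb Z^2)^n$ record the squares of side $\delta$ containing the entries of $y$. For a random vector $W\in\dC^k$ with a density and a finite second moment, $H([W]_\delta)+2k\ln\delta$ decreases to $h(W)$ as $\delta\to0$ along powers of $2$. In particular
$$
\frac1nH([y]_\delta\,|\,G)+2\ln\delta\ \ge\ \frac1nh(y\,|\,G)=\ln(\pi e\eta)-\frac2n\,\dE\ln|\det(A-z)|,
$$
and the right side converges to \eqref{eq:bethe}. We apply Proposition \ref{prop:count} to $c=[y]_\delta$ and add $2\ln\delta$ to both sides. The dimensions match, since $|S|-\frac12\sum_{v\sim o}2=1$. Letting $\delta\to0$, monotone convergence gives
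$$
\dE\Big[h_T(Z_S)-\frac12\sum_{v\sim o}h_T(Z_{ov})\Big]\le\dE\Big[h_T(Y_S)-\frac12\sum_{v\sim o}h_T(Y_{ov})\Big].
$$
All terms are finite: $h_T(Y_B)$ is at least $h_T(Z_B)$, and at most the entropy of independent Gaussian variables with the same second moments. Since $I_T(X_B;Y_B)=h_T(Y_B)-h_T(Z_B)$, the theorem follows. \qed

\subsection{Proof of Theorem \ref{th:gauss}}

On a finite tree, $X=0$ because $E$ is not an eigenvalue. Assume that $T$ is infinite. Its \emph{core} is the subtree formed by the edges whose two branches are infinite. For the same reason as above, $X$ is determined on every finite branch $T_{vo}$ by $X_o$, and $X_v=-g_{vo}(E)X_o$.

\paragraph{The reverse inequality.}
Let $z=E+i\eta$ and $\phi_{uv}=f_{uv}(X)/\sqrt{\Im g_{uv}}$. We have $b_o(X)=-i\eta X_o$. By \eqref{eq:indep}, observing $Y_S$ amounts to observing the vector
$$
\sqrt s\,\big(-i\sqrt\eta X_o,\ (\phi_{vo})_{v\sim o}\big)
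$$
in standard complex Gaussian noise. Similarly, observing $Y_{ov}$ amounts to observing $\sqrt s(\phi_{vo},\phi_{ov})$ in such noise. Write $\mmse(\phi|\,\cdot\,)=\dE_T|\phi-\dE_T[\phi\,|\,\cdot\,]|^2$. The I-MMSE formula \cite{GSV} states that the derivative in $s$ of the mutual information is the sum of the mean square errors of the coordinates:
\begin{align*}
\partial_sI_T(X_S;Y_S)&=\eta\,\mmse(X_o|Y_S)+\sum_{v\sim o}\mmse(\phi_{vo}|Y_S),\\
\partial_sI_T(X_{ov};Y_{ov})&=\mmse(\phi_{vo}|Y_{ov})+\mmse(\phi_{ov}|Y_{ov}).
\end{align*}
Theorem \ref{th:entropy} at $s=1$ and unimodularity give
\begin{equation}\label{eq:gap}
\int_0^1\dE\sum_{v\sim o}\big(\mmse(\phi_{vo}|Y_{ov})-\mmse(\phi_{vo}|Y_S)\big)\,ds\le\eta\,\dE X_o^2 .
\end{equation}
Each summand is non-negative, since $Y_{ov}$ is part of $Y_S$.

\paragraph{The limit $\eta\to0$.}
If $T_{vo}$ is infinite, $\phi_{vo}$ converges in $L^2(\dE_T)$ by \eqref{eq:01}. If $T_{vo}$ is finite, then $f_{vo}(X)=O(\eta)X_o$ and $\Im g_{vo}\ge\eta|g_{vo}|^2$, so $\phi_{vo}\to0$. The joint law of $X_S$ and the above observations thus converges in total variation, and the mean square errors converge. The limiting observations are the restrictions of $\sqrt sX+Z$, where $Z$ now has covariance
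$$
\Gamma=\Im R(E+i0).
$$
By Fatou's lemma in \eqref{eq:gap}, there is $s>0$ such that, a.s., $\phi_{vo}$ has the same conditional expectation given the star and given the edge, for every core edge $ov$. As $g_{vo}(E)$ is not real, the real and imaginary parts of $\phi_{vo}$ span the same space as $X_o$ and $X_v$.

Since $\Gamma$ is real, $\Im Z$ is independent of $(X,\Re Z)$ and may be discarded. Multiplying $X$ by a constant, we reach the following statement. Let $Z$ be a \emph{real} centered Gaussian field with covariance $\Gamma$, independent of $X$ given $T$, and let $Y=X+Z$. Then a.s., for every core edge $ov$,
\begin{equation}\label{eq:key}
\dE_T[X_{ov}\,|\,Y_S]=\dE_T[X_{ov}\,|\,Y_{ov}].
\end{equation}

\paragraph{Branching vertices.}
Let $o$ be a core vertex with $k\ge2$ neighbors in the core. Let $V$ be the space of real functions on $S$ which satisfy the eigenvalue equation at $o$, and $y_v=-g_{vo}(E)y_o$ for each finite branch $T_{vo}$. It has dimension $k$ and contains $X_S$. By \eqref{eq:indep} and \eqref{eq:01}, $Z_S$ is a non-degenerate Gaussian vector of $V$, and $Z_{ov}$ is non-degenerate for each core edge $ov$. We give $V$ the inner product which makes $Z_S$ standard. The posterior mean $m(y)=\dE_T[X_S|Y_S=y]$ is then the gradient of the smooth function
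$$
L(y)=\ln\dE_T\exp\big(\langle X_S,y\rangle-\|X_S\|^2/2\big).
$$

For a core neighbor $v$, let $w_v=y_v-\tau_vy_o$ with $\tau_v=\Gamma_{ov}/\Gamma_{oo}$. Under the law of $Z_S$, the $w_v$ are independent of $y_o$. Their sum is a multiple of $y_o$ by the eigenvalue equation, hence it is zero. So $y\mapsto(y_o,w)$ identifies $V$ with the orthogonal sum of $\dR$ and $\{w\in\dR^k:\sum_v w_v=0\}$. By \eqref{eq:key} and continuity, $m_o$ and $w_v(m)$ depend only on $(y_o,w_v)$, for each $v$.

Suppose $k\ge3$. For $v\ne v'$, the forms $y_o,w_v,w_{v'}$ are linearly independent. Hence $m_o=\alpha(y_o)$ is a function of $y_o$ alone. Therefore $L$ is the sum of a function of $y_o$ and a function of $w$, and $w_v(m)=\beta_v(w_v)$ for some function $\beta_v$. We have $\sum_v\beta_v(w_v)=0$ whenever $\sum_vw_v=0$. Differentiating gives $\beta_v'(w_v)=\beta_{v'}'(w_{v'})$, with $w_v$ and $w_{v'}$ arbitrary. All the $\beta_v'$ are thus equal to one constant $\beta$, and
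\begin{equation}\label{eq:m}
m_o=\alpha(y_o),\qquad m_v=\beta y_v+\tau_v\big(\alpha(y_o)-\beta y_o\big)+\text{const}.
\end{equation}

\paragraph{Propagation along the core.}
Call an edge $ov$ \emph{good} if both its ends have at least three core neighbors and $\Gamma_{ov}\ne0$. By \eqref{eq:schur}, $\Gamma_{ov}=0$ if and only if $g_{ov}g_{vo}$ is real. Suppose that good edges have probability zero. By the independence in (P1), $\arg g(E)=\pi/2$ a.s.\ on the event that the root has at least two children with infinite progeny. But attaching a leaf to the root preserves this event and adds $1/E\neq 0$ to $1/g(E)$, which contradicts (P2). So good edges have positive probability, and by (P3) an infinite tree a.s.\ contains one.

Let $ov$ be good. By \eqref{eq:key}, the posterior mean on this edge is the same whether we compute it from the star of $o$ or from the star of $v$. From the side of $v$, the coordinate $m_v$ depends only on $y_v$. Since $\tau_v\ne0$, \eqref{eq:m} forces $\alpha'\equiv\beta$. So the posterior mean on $ov$ has the form $\beta y+\text{const}$.

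If the posterior mean has this form on one core edge at a vertex, it has this form on the whole star, with the same $\beta$. For $k\ge3$ this follows from \eqref{eq:m}. For $k=2$, restriction to the edge is a bijection on $V$. As the core is connected, $m(y)=\beta y+\text{const}$ on every core star, with a common $\beta$.

Thus $L$ is quadratic. By uniqueness of the Laplace transform, $\beta\in[0,1)$ and $X_S$ is Gaussian given $T$, with covariance $\theta\Gamma$ where $\theta=\beta/(1-\beta)$. A vertex $v$ outside the core lies in a finite branch attached to a core vertex $o$. Then $X_v=\kappa X_o$ for a real $\kappa$ determined by the branch. The field $Z$ also solves $AZ=EZ$, so $\Gamma_{vv}=\kappa^2\Gamma_{oo}$. Hence $X_v$ is Gaussian with variance $\theta\Gamma_{vv}$ at every vertex. Finally, $\theta$ does not depend on the root, so it is a.s.\ constant by (P3). \qed

\section{Local law at the optimal scale}\label{sec:local}

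In this section $E\in\Sigma$ is fixed and $z=E+i\eta$ with $0<\eta\le1$. For a graph on $n$ vertices, set
$$
M_n(E)=\sup_{\eta>0}\frac1n\sum_v\Im R_{vv}(z)+\frac1n\sum_v\sup_{\eta>0}|R_{vv}(z)|^{1/2}.
$$

\subsection{Adding a leaf}

Attaching a leaf to $v$ changes $R_{vv}(z)=h$ into $\Phi_z(h)=h/(1+h/z)$. For a rooted graph $t$, let $N(t)$ be the number of neighbors of the root which have degree $1$. Fix a countable measure-determining family $\mathcal F$ of bounded functions $F(t,h)$, each depending on a ball of finite radius in $t$ and Lipschitz in $h$ on the Riemann sphere. Set
$$
\Delta_F(z)=\int N(t)F(t,h)\,d\nu_n(z)-de^{-d}\int F(t^+,\Phi_z(h))\,d\nu_n(z).
$$

\begin{lemma}\label{le:leaf}
For $F\in\mathcal F$, we have $\dE\,\Delta_F(z)^2\le C/(n\eta)$, where $C$ depends only on $F$, $E$ and $d$.
\end{lemma}

\begin{proof}
For a graph $G$, let $\varphi(G,v)=F([G,v]^+,\Phi_z(R_{vv}))$, and let $\bar\varphi(G)$ be its average over $v$. When $\ell$ has degree $1$, let $v_\ell$ be its neighbor. Then $\Delta_F=\frac1n\sum_\ell D_\ell$, where
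$$
D_\ell=\IND_{\{\deg(\ell)=1\}}\,\varphi(G_n-\ell,v_\ell)-de^{-d}\bar\varphi(G_n).
$$
The $D_\ell$ are bounded and exchangeable, so it suffices to bound $\dE D_1D_2$.

If $R^{(x)}$ is the resolvent after deleting a vertex $x$, then
$$
\sum_{w\ne x}|R_{ww}-R^{(x)}_{ww}|\le\sum_w\frac{|R_{wx}|^2}{|R_{xx}|}=\frac{\Im R_{xx}}{\eta|R_{xx}|}\le\frac1\eta .
$$
Deleting a given vertex therefore changes $\varphi(\cdot,v)$, for $v$ uniform, by at most $C/(n\eta)$ in expectation. Let $G'=G_n-\{1,2\}$. For $\ell=1,2$, define $D'_\ell$ like $D_\ell$, with $G'$ in place of both $G_n-\ell$ and $G_n$, and counting only the neighbors of $\ell$ in $G'$. Given $G_n-\ell$ and $\deg(\ell)=1$, the vertex $v_\ell$ is uniform. Hence $\dE|D_\ell-D'_\ell|\le C/(n\eta)$. Given $G'$, the variables $D_1'$ and $D_2'$ are independent with mean $O(1/n)$. The lemma follows.
\end{proof}

\begin{lemma}[Dichotomy]\label{le:dicho}
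Let $z_n=E+i\eta_n$ with $\eta_n\to0$ and $n\eta_n\to\infty$. Along a subsequence, take graphs $G\in\cG_n$ such that $M_n(E)$ is bounded and $\Delta_F(z_n)\to0$ for all $F\in\mathcal F$. Then $\nu_n(z_n)$ is tight. If $\nu$ is a limit point and $(T,h)$ has law $\nu$, then either $\nu=\nu_E$ or $\Im h=0$ a.s.
\end{lemma}

\begin{proof}
Tightness follows from the bound on $M_n(E)$. Assume that $\nu_n(z_n)\to\nu$, and let $x$ be a real centered Gaussian vector with covariance $\Im R(z_n)=\eta_n((A-E)^2+\eta_n^2)^{-1}$. Then
$$
\dE\|x\|^2\le nM_n(E),\qquad \dE\|(A-E)x\|^2\le n\eta_n .
$$
The covariance has norm at most $1/\eta_n$. By the Poincar\'e inequality, the integral against $\bar U(G,x)$ of a function which is $1$-Lipschitz in the mark has variance at most $1/(n\eta_n)$. So $\bar U(G,x)$ converges in probability to the law of $(T,\sqrt{\Im h}\,\mathcal N)$.

Choosing realizations of $x$ and a further subsequence, we obtain a typical $(T,X)$ with $\dE X_o^2<\infty$ and $AX=EX$, such that $(T,X_o)$ has this law. By Theorem \ref{th:gauss}, $X_o$ is Gaussian given $T$. A mixture of centered Gaussian laws is Gaussian only if the variance is constant. Therefore, for some constant $\theta\ge0$,
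\begin{equation}\label{eq:theta}
\Im h=\theta\Im g(E)\qquad\nu\text{-a.s.}
\end{equation}

Assume $\theta>0$, and let $\nu^+$ be the law of $(T^+,\Phi_E(h))$. Since $\Delta_F(z_n)\to0$, we have $de^{-d}\nu^+=N\nu$. So $\nu^+$ is absolutely continuous with respect to $\nu$, and \eqref{eq:theta} remains true after attaching $j=1$ or $2$ leaves to the root. This operation divides $\Im h$ by $|1+jh/E|^2$ and $\Im g$ by $|1+jg/E|^2$. On infinite trees $\Im g>0$, and we get
$$
|1+jh/E|^2=|1+jg/E|^2,\qquad j=1,2 .
$$
These two equations give $\Re h=\Re g$ and $|h|=|g|$, that is, $h=g(E)$. On finite trees $h=g(E)$ as well, because $E$ is not an eigenvalue. Hence $\nu=\nu_E$.
\end{proof}

\subsection{Proof of Theorem \ref{thC}}

Set $z_{n,j}=E+i2^j\eta_n$. For fixed $\eta$, the measure $\nu_n(E+i\eta)$ converges in probability to the law of $(T,g(E+i\eta))$, locally uniformly in $\eta>0$. We may thus choose $j_n\ge0$ such that $2^{j_n}\eta_n\to0$ and $\nu_n(z_{n,j_n})\to\nu_E$ in probability. By Lemma \ref{le:leaf},
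$$
\dE\max_{j\le j_n}\Delta_F(z_{n,j})^2\le\frac{2C}{n\eta_n}\to0 .
$$
So there are sets $\cG_n'\subset\cG_n$, of probability tending to $1$, along which $\nu_n(z_{n,j_n})\to\nu_E$ and $\max_{j\le j_n}|\Delta_F(z_{n,j})|\to0$ for every $F\in\mathcal F$.

Fix $L$ and, along a subsequence, take graphs in $\cG'_n$ with $M_n(E)\le L$. Set
$$
\psi_{n,j}=\frac1n\sum_v\min(1,\Im R_{vv}(z_{n,j})),\qquad\psi=\dE\min(1,\Im g(E))>0 .
$$
By Lemma \ref{le:dicho}, for any choice of $j(n)\le j_n$, the only possible limit points of $\psi_{n,j(n)}$ are $0$ and $\psi$. Moreover $\psi_{n,j_n}\to\psi$. Since $\eta\Im R_{vv}(E+i\eta)$ is non-decreasing in $\eta$, and $\eta^{-1}\Im R_{vv}(E+i\eta)$ is non-increasing, the ratio of $\psi_{n,j}$ to $\psi_{n,j+1}$ lies in $[1/2,2]$.

Suppose that $\psi_{n,0}<\psi/2$ for infinitely many $n$, and let $j(n)$ be the largest $j\le j_n$ with $\psi_{n,j}<\psi/2$. For large $n$ we have $j(n)<j_n$, so $\psi_{n,j(n)}\in[\psi/4,\psi/2)$. This is a contradiction. Lemma \ref{le:dicho} now gives $\nu_n(z_{n,0})\to\nu_E$. We have proved that, for all $E\in\Sigma$ and all $L$,
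$$
\dP\big(\dist(\nu_n(E+i\eta_n),\nu_E)>\eps,\ M_n(E)\le L\big)\to0 .
$$
We integrate over $B$ by dominated convergence. By \eqref{eq:weak}, $\int_B\dP(M_n(E)>L)\,dE\le C_B/L$, and it remains to let $L\to\infty$. \qed

\section{Proofs of Theorem \ref{thA} and Corollary \ref{corB}}\label{sec:eigen}

We use the following fact, proved in Section \ref{sec:dos}.

\begin{proposition}\label{prop:dos}
There is a Borel set $\Sigma_0\subset\Sigma$, with $\Sigma\setminus\Sigma_0$ Lebesgue-null, on which $\mu$ coincides with $\rho(E)\,dE$.
\end{proposition}

\paragraph{Limit points.}
Let $x_k=\sqrt n\,u_k$, and let $\Pi_n$ be the law of $(\lambda_k,U(G_n,x_k))$, where $k$ is uniform and independent of $G_n$. This sequence is tight. We work along a subsequence where it converges to some $\Pi$, whose first marginal is $\mu$. For $\Pi$-almost every $(E,\cL)$, the law $\cL$ is typical, $\dE_\cL X_o^2\le1$, and $AX=EX$ under $\cL$.

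Let $F$ be a bounded local function of the rooted graph. By Parseval's identity,
$$
\frac1n\sum_k\Big(\frac1n\sum_vF([G_n,v])\,x_k(v)\Big)^2\le\frac{\|F\|_\infty^2}n .
$$
The map $\cL\mapsto\dE_\cL[F(T)X_o]$ is continuous on $\{\dE_\cL X_o^2\le1\}$. Hence $\dE_TX_o=0$ under $\Pi$-almost every $\cL$. By Theorem \ref{th:gauss}, for $\Pi$-almost every $(E,\cL)$ with $E\in\Sigma$,
\begin{equation}\label{eq:almost}
\text{the law of $(T,X_o)$ under $\cL$ is $\cW_E$, provided that }\dE_\cL X_o^2=1 .
\end{equation}

\paragraph{No loss of mass.}
Let $\mathcal K\subset\Sigma_0$ be compact. Fix $K,J,b>0$ and set $\eta=K/n$. With $P_\eta$ the Poisson kernel,
$$
\frac1\pi\Im R_{vv}(E+i\eta)=\frac1n\sum_kP_\eta(E-\lambda_k)\,x_k(v)^2 .
$$
If $\Im R_{vv}(E+i\eta)<b$ and $|\lambda_k-E|\le J\eta$, then $x_k(v)^2\le M$ with $M=bK(1+J^2)$. After averaging over $v$ and integrating over $E$, the terms with $|\lambda_k-E|>J\eta$ contribute at most $\int_{|t|>J\eta}P_\eta(t)dt\le1/J$. Therefore
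\begin{align*}
a(n,K)&:=\int_{\mathcal K}\dE\,\frac1{\pi n}\sum_v\Im R_{vv}(E+i\eta)\,\IND_{\{\Im R_{vv}(E+i\eta)<b\}}\,dE\\
&\le\frac1J+\int\IND_{\{\dist(E,\mathcal K)\le J\eta\}}\,\dE_\cL\min(X_o^2,M)\,d\Pi_n(E,\cL).
\end{align*}
Since $\mathcal K$ is closed, letting $n\to\infty$ and then $J\to\infty$ gives, for every $K$,
$$
\limsup_na(n,K)\le\int\IND_{\{E\in\mathcal K\}}\,\dE_\cL X_o^2\,d\Pi .
$$
The right side does not depend on $K$. The same bound thus holds for $a(n,K_n)$, if $K_n\to\infty$ slowly enough. By Theorem \ref{thC},
$$
\liminf_na(n,K_n)\ge\frac1\pi\int_{\mathcal K}\dE\big[\Im g(E)\,\IND_{\{\Im g(E)<b\}}\big]\,dE .
$$
Letting $b\to\infty$ and using Proposition \ref{prop:dos}, we find
$$
\int\IND_{\{E\in\mathcal K\}}\,\dE_\cL X_o^2\,d\Pi\ \ge\ \int_{\mathcal K}\rho\ =\ \mu(\mathcal K).
$$
As $\dE_\cL X_o^2\le1$, equality holds for $\Pi$-almost every $(E,\cL)$ with $E\in\mathcal K$. By inner regularity and \eqref{eq:almost}, we conclude:
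\begin{equation}\label{eq:final}
\text{for $\Pi$-almost every $(E,\cL)$ with $E\in\Sigma_0$, the law of $(T,X_o)$ under $\cL$ is $\cW_E$.}
\end{equation}

\paragraph{Proof of Theorem \ref{thA}.}
Let $I=[E-\delta,E+\delta]$. Since \eqref{eq:final} holds for every limit point $\Pi$, the $\limsup$ in $n$ in the theorem is at most
$$
\frac1\delta\Big(\mu(I\setminus\Sigma_0)+\int_{I\cap\Sigma_0}\IND_{\{\dist(\cW_{E'},\cW_E)\ge\eps\}}\,\rho(E')\,dE'\Big).
$$
The map $E'\mapsto\cW_{E'}$ is measurable with values in a separable metric space. By the Lebesgue differentiation theorem, this bound tends to $0$ with $\delta$ for almost every $E\in\Sigma_0$. The same theorem gives $\mu(I)\sim2\delta\rho(E)$. \qed

\paragraph{Proof of Corollary \ref{corB}.}
Consider the random measure $\frac1n\sum_k\delta_{(\lambda_k,\bar U(G_n,x_k))}$. Any of its limits in law has first marginal $\mu$ a.s. By \eqref{eq:final}, its restriction to $\Sigma_0$ is then a.s.\ equal to $\int\delta_{(E,\cW_E)}\,\rho(E)\,dE$. Choose $M$ so large that the energies for which $\dE_{\cW_E}\min(X_o^2,M)>1-\eps/2$ have $\rho$-mass at least $\int\rho-\eps/2$. This condition on the law is open. So, with probability tending to $1$, at least $(\int\rho-\eps)n$ indices $k$ satisfy
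$$
\frac1n\sum_v\min(x_k(v)^2,M)>1-\eps/2 .
$$
For such $k$ and $|B|\le cn$, we have $\sum_{v\in B}u_k(v)^2\le\eps/2+cM$. We take $c=\eps/(2M)$. \qed

\section{Density of states on the absolutely continuous spectrum}\label{sec:dos}

In this section we prove Proposition \ref{prop:dos}. We must show that the mean $\dE\mu_T^{\rm s}$ of the singular part of $\mu_T$ has zero density almost everywhere on $\Sigma$.

The \emph{skeleton} of an infinite rooted tree is the set of vertices with infinite progeny. For a vertex $v$, let $g_v$ be the function $g$ of the tree of its descendants. For $\Im w>0$, let $W(w)=(1+|w|^2)/\Im w$, and set $W_v=W(g_v(E+i\eta))$. We have $W(-1/w)=W(w)$, and $W(w+w')\le2(1+|w'|^2)W(w)$ when $\Im w'\ge0$.

\begin{lemma}\label{le:tail}
For every $E\in\Sigma$, there is $c>0$ such that $\sup_{0<\eta\le1}\dE[W_o^c\,|\,T\text{ infinite}]<\infty$.
\end{lemma}

\begin{proof}
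We condition on $T$ being infinite. The root has $N\ge1$ skeleton children, and $p=\dP(N=1)<1$. Their trees are independent copies of $T$, independent of the finite trees of the other children. Call their $W$-values $W_1,\dots,W_N$. Let
$$
D=2+2\Big(|E|+1+\sum_{v\sim o}\sup_\eta|g_v|\Big)^2,
$$
and let $D'$ be the same quantity with the sum restricted to the children outside the skeleton. By the definition of $\Sigma$, $\dE D^{1/4}<\infty$.

We have $W_o=W(z+\sum_{v\sim o}g_v)$. Hence $W_o\le D/\eta$ in all cases, $W_o\le D'W_1$ if $N=1$, and $W_o\le D\sqrt{W_1W_2}$ if $N\ge2$. For $c\le1/16$, the moment $m=\dE W_o^c$ is thus finite. By independence and H\"older's inequality,
$$
m\le p\,\dE[D'^c]\,m+C\big(\dE W_o^{2c/3}\big)^{3/2}.
$$
For any $a>0$, we have $\dE W_o^{2c/3}\le a^{2c/3}+m^{2/3}\,\dP(W_o>a)^{1/3}$. Therefore
$$
m\le\big(p\,\dE[D'^c]+2C\,\dP(W_o>a)^{1/2}\big)\,m+2Ca^c .
$$
By \eqref{eq:01}, $\sup_{\eta\le1}W_o<\infty$ a.s. Taking $c$ small and then $a$ large makes the coefficient of $m$ smaller than $1$, uniformly in $\eta$.
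\end{proof}

\paragraph{Rich trees.}
Let $\Sigma_k$ be the set of $E\in\Sigma$ for which Lemma \ref{le:tail} holds with $c=2/k$. Then $\Sigma=\bigcup_k\Sigma_k$. Fix $k$.

Given $r\ge1$, remove from an infinite $T$ all strict descendants of the skeleton vertices at depth $r$. This leaves a finite tree $t$, in which these vertices form a distinguished set $\partial t$. Let $\Omega_t$ be the event that $t$ is obtained. On $\Omega_t$, the trees below $\partial t$ are independent copies of $T$ conditioned to be infinite.

Call a vertex \emph{branching} if it is not the root, is not in $\partial t$, and has at least two skeleton children. Call $t$ \emph{rich} if every path from $o$ to $\partial t$ contains at least $2k$ branching vertices. Since $p<1$, every infinite ray of the skeleton a.s.\ branches infinitely often. By K\"onig's lemma, the countably many events $\Omega_t$ with $t$ rich cover $\{T\text{ infinite}\}$, up to a null set.

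Let $t$ be rich and $E\in\Sigma$. Suppose that $\psi\in\dC^t$ satisfies $\psi_o\ne0$, and $(A-E)\psi=0$ outside $\{o\}\cup\partial t$. Call a skeleton vertex $v$, with parent $\hat v$, \emph{active} if $(\psi_v,\psi_{\hat v})\ne(0,0)$. We claim that
\begin{equation}\label{eq:active}
\text{at least $k$ vertices of $\partial t$ are active.}
\end{equation}

First, an active vertex $v\notin\partial t$ has an active skeleton child. Otherwise $\psi$ vanishes at $v$ and at its skeleton children. It then vanishes on the finite trees hanging from $v$, because $E$ is not one of their eigenvalues, and the equation at $v$ gives $\psi_{\hat v}=0$. Since $\psi_o\ne0$, there is therefore a path of active vertices from a child of $o$ to $\partial t$.

Next, $\psi$ cannot vanish at two consecutive branching vertices of this path. Otherwise it would solve the eigenvalue equation on the finite tree lying between them, so it would vanish there, and the path would not be active. Hence $\psi$ is non-zero at $k$ or more branching vertices of the path. Each of them has a second active skeleton child, which leads to a new active vertex of $\partial t$. This proves \eqref{eq:active}.

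\paragraph{Proof of Proposition \ref{prop:dos}.}
Let $t$ be rich and $E\in\Sigma_k$. By \eqref{eq:active} and linear algebra, there is a constant $C=C(t,E)$ such that, for every $J\subset\partial t$ with $|J|<k$ and every $\psi\in\dC^t$,
\begin{equation}\label{eq:lin}
|\psi_o|^2\le C\max_{v\in\partial t\setminus J}\big(|\psi_v|^2+|\psi_{\hat v}|^2\big)+C\max_{w\notin\{o\}\cup\partial t}|((A-E)\psi)_w|^2 .
\end{equation}
On $\Omega_t$, take $\psi=R(z)e_o/g(z)$ with $z=E+i\eta$ and $\eta\le1$. Then $\psi_o=1$ and
$$
a:=\eta\|\psi\|^2=\frac{\Im g}{|g|^2}\le\frac1{\Im g}.
$$
Away from the root, $(A-E)\psi=i\eta\psi$, so the last maximum in \eqref{eq:lin} is at most $a$. For $v\in\partial t$, we have $\psi_v=-g_v\psi_{\hat v}$, and the descendants of $v$ contribute $|\psi_{\hat v}|^2\Im g_v$ to $a$. Hence $|\psi_v|^2+|\psi_{\hat v}|^2\le aW_v$.

Let $J$ consist of the $k-1$ vertices of $\partial t$ with the largest $W_v$, and let $W_{(k)}\ge1$ be the $k$-th largest value. Then \eqref{eq:lin} gives $1\le2CaW_{(k)}$, that is, $\Im g(z)\le2CW_{(k)}$. By independence,
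$$
\dE[W_{(k)}^2\,|\,\Omega_t]\le\binom{|\partial t|}{k}\,\dE[W_o^{2/k}\,|\,T\text{ infinite}]^k,
$$
which is bounded uniformly in $\eta$. So $\IND_{\Omega_t}\Im g(E+i\eta)$ is uniformly integrable.

It follows that, at almost every $E\in\Sigma_k$, the density of $\dE[\IND_{\Omega_t}\mu_T]$ is $\pi^{-1}\dE[\IND_{\Omega_t}\Im g(E)]$. This is also the density of $\dE[\IND_{\Omega_t}\mu_T^{\rm ac}]$. Hence $\dE[\IND_{\Omega_t}\mu_T^{\rm s}]$ is singular on $\Sigma_k$. Finite trees only charge a countable set of energies. Summing over rich $t$, and then over $k$, we conclude that $\dE\mu_T^{\rm s}$ is singular on $\Sigma$. We obtain $\Sigma_0$ by removing from $\Sigma$ a Lebesgue-null set which carries it. \qed

\end{document}
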